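\documentclass[10pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage{enumitem}
\setlist[enumerate]{label=({\it\roman*})}
\numberwithin{equation}{subsection}
\newtheorem{Theorem}{Theorem}[subsection]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\NA}{\mathcal{N}}
\newcommand{\NS}{\mathcal{N}^\sharp}
\newcommand{\Unf}{\mathrm{U}}
\newcommand{\Low}[1]{\underline{#1}}
\newcommand{\Def}[1]{\emph{#1}}

\title[Generating series of unambiguous generating systems]
{Unambiguous generating systems, \\ unfoldings of real branches, \\
and decidability of $\N$-algebraicity}
\author{Claude}
\date{Autonomous unpublished manuscript}

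\begin{document}

\begin{abstract}
Unambiguous bud generating systems and unambiguous context-free grammars
have the same generating series, called $\N$-algebraic. We characterize
these among all algebraic series in one variable, and so obtain the
counterpart of the theorem of Berstel and Soittola on regular languages.
The known condition on critical exponents is not sufficient. Two more
conditions are needed, both about the real continuation of the series
past its dominant singularity. One is an inequality, and the other is
read from a finite unfolding process. As consequences, $\N$-algebraicity
is decidable, nonnegative real weights produce no new integer series,
and the number of nonlinear components of a grammar gives an infinite
hierarchy, even among series with a square-root singularity.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}
An unambiguous grammar translates into a system of polynomial equations
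with nonnegative integer coefficients. This principle goes back to
Chomsky and Sch\"utzenberger~\cite{CS63} for words. Giraudo~\cite{Gir19}
extended it to bud generating systems, which generate elements of an
arbitrary operad, and proved that the generating series of their
languages are algebraic in the unambiguous case. The solutions of such
systems of equations are the $\N$-algebraic series~\cite{SS78}.
\smallbreak

In practice the question often comes the other way round. One finds
that a family of objects has an algebraic generating series, and one
wants to know whether some grammar accounts for it. For rational series
and regular languages, this was settled by Berstel~\cite{Ber71} and
Soittola~\cite{Soi76} (see also~\cite{KOE78}), and the answer depends
only on dominant poles. The algebraic case is discussed by
Bousquet-M\'elou~\cite{BM06} and by Banderier and Drmota~\cite{BD15}.
The Drmota--Lalley--Woods theorem~\cite[Section VII.6]{FS09} says that
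irreducible nonlinear systems have square-root singularities. The
closest result to ours is that of~\cite{BD15}: the critical exponent of
an $\N$-algebraic series is of the form $2^{-k}$ or $-m2^{-k}$. To our
knowledge, no necessary and sufficient condition and no decision
procedure have been given.
\smallbreak

We provide both. A series which is finite at its radius of convergence
$\rho$ can be continued along the real points of its algebraic curve.
When it is $\N$-algebraic, this continuation turns back at $\rho$ and
has to stay above the graph of the series. It may oscillate and return
to $\rho$ many times, but only in certain patterns. We recognize these
patterns by extracting square roots repeatedly, a process that we call
unfolding. Theorem~\ref{thm:main} states that there is no other
obstruction. It covers all algebraic series, with no genericity
assumption.
\smallbreak

It follows that $\N$-algebraicity is decidable
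(Theorem~\ref{thm:decidable}), and that an integer series defined by a
system with nonnegative real coefficients is $\N$-algebraic
(Theorem~\ref{thm:fatou}). Unfolding also bounds from below the number
of nonlinear components of any system defining a given series. This
number is unbounded on series with coefficients of order
$\rho^{-n}n^{-3/2}$ (Theorem~\ref{thm:hierarchy}).
\smallbreak

The proof borrows several ideas. Positivity comes from Bernstein
expansions. Integrality comes from a normalization argument of Artin and
Mazur~\cite{AM65}, and from rounding coefficients of high degree as
in~\cite{Fer80,Har84}. Placing an arbitrary curve in the unordered
directions of a monotone system is inspired by Smale~\cite{Sma76}.
\smallbreak

Section~\ref{sec:statement} gives the definitions and the main theorem,
and Section~\ref{sec:necessity} proves that its conditions are
necessary. Section~\ref{sec:frames} develops a way of producing positive
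systems by approximation, which Section~\ref{sec:sufficiency} uses to
prove sufficiency. Consequences and examples are gathered in
Section~\ref{sec:examples}.

\subsubsection*{General notations and conventions}
The coefficient of $t^n$ in $f$ is $\langle t^n,f\rangle$. A series $g$
is \Def{dominated} by $f$ if
$|\langle t^n,g\rangle|\leq\langle t^n,f\rangle$ for all $n$. We write
$f=f_{<N}+f_{\geq N}$ according to degrees, and call $f_{\geq N}$ a
\Def{tail}. The \Def{shift} of $f$ is $(f-f(0))/t$, and its
\Def{$m$-sections} are the series
$\sum_n\langle t^{mn+i},f\rangle t^n$, $0\leq i<m$. A series with
nonnegative coefficients is \Def{aperiodic} if its radius $\rho$ is
finite and is its only singularity of modulus $\rho$. A function is
\Def{real} if it commutes with complex conjugation. Vectors are compared
coordinatewise. By \Def{Dini's argument} we mean the following fact: if
continuous functions on a compact set increase pointwise to a positive,
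possibly infinite, limit, then they are eventually positive everywhere.

\section{Positive systems and real branches} \label{sec:statement}
We first recall $\N$-algebraic series and relate them to bud generating
systems. We then introduce unfolding and state the characterization.

\subsection{Positive systems}
A \Def{positive system} is a finite system $Y=P(t,Y)$ with
$P_i\in\N[t,Y]$, $P(0,0)=0$, and $\partial_YP(0,0)$ nilpotent. It has a
unique solution in series without constant term, which is the limit of
the iterates of $P$ starting from $0$. The set $\NA$ of
\Def{$\N$-algebraic series} consists of the series $c+Y_i$, $c\in\N$.
Replacing $\N$ by $\R_+$ gives the \Def{$\R_+$-algebraic series}. We set
$\NS:=\NA+\Z[t]$. A polynomial of $\NA[Y]$ is \Def{proper} if its
coefficients in degrees $0$ and $1$ vanish at $t=0$.

\begin{Lemma} \label{lem:closure}
The set $\NA$ is a semiring, stable under substitution of its elements
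without constant term. Moreover,
\begin{enumerate}
\item a series of $\N[[t]]$ is in $\NA$ if and only if its shift is, and
if and only if all its $m$-sections are. In particular,
$\NS\cap\N[[t]]=\NA$;
\item if $Y_1,\dots,Y_n\in t\N[[t]]$ satisfy $Y_i-P_i(Y)\in\NS$ with all
$P_i$ proper, then all $Y_i$ are in $\NA$.
\end{enumerate}
\end{Lemma}
\begin{proof}
Joining systems proves the first sentence, and shows that $\NA$ contains
the solution of any system $Z=P(Z)$ with all $P_i$ proper.

For (i), substitute $Y_i=\sum_{j=1}^mt^j(c_{ij}+Y_{ij}(t^m))$, with
$Y_{ij}(0)=0$, in a positive system and separate the exponents modulo
$m$. In the equation of $Y_{ij}$, a term $cY_{i'j'}$ with $c$ constant
occurs only if $j'<j$, or if $j'=j$ and $P_i$ has the term $cY_{i'}$. So
the $Y_{ij}$ solve a positive system. The case $m=1$ gives the shift,
and the converses are clear.

For (ii), let $g:=Y-P(Y)$ and $Z:=Y_{\geq N}$. Comparing terms of degree
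at least $N$ gives
\[
Z=g_{\geq N}+P(Y_{<N})_{\geq N}+\bigl(P(Y_{<N}+Z)-P(Y_{<N})\bigr).
\]
For large $N$, the right-hand sides are proper polynomials in $Z$.
\end{proof}

It is classical that the elements of $\NA$ are, up to their constant
terms, the generating series of unambiguous context-free
languages~\cite{SS78,BM06}. The next statement uses the terminology
of~\cite{Gir19}, which is not needed afterwards.

\begin{Proposition}
A series without constant term is in $\NA$ if and only if it is the
generating series of the language of an unambiguous bud generating
system whose ground operad is locally finite and whose unary rules
finitely factorize the bud operad.
\end{Proposition}
\begin{proof}
By~\cite[Section 3.3]{Gir19}, such a generating series is a sum of
components of a system $Y_c=\epsilon_ct+g_c(Y)$. Here $c$ runs over the
colors, $\epsilon_c\in\{0,1\}$, and $g_c$ has one monomial for each rule
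of output color $c$. A cycle of unary rules would give infinitely many
expressions for some element of arity $1$, so the system is positive.

Conversely, take a positive system. By substitutions, assume that the
only term of total degree $1$ in $P_i$ is $c_it$. Use the indices $i$
as colors, together with enough terminal colors $\tau_1,\tau_2,\dots$.
For each other monomial of $P_i$, counted with multiplicity, create a
generator of a free operad and a rule on this generator, of output color
$i$, whose input colors spell the monomial with $\tau_1$ for $t$. For
$j\leq c_i$, add the rule on the unit with output color $i$ and input
color $\tau_j$. A generated element determines its syntax tree, and the
initial color $i$ gives the series $Y_i$.
\end{proof}

\subsection{The characterization}

\subsubsection{Real branches}
Let $f$ be an algebraic series with nonnegative coefficients and finite
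radius $\rho$. Both $t$ and $f$ are meromorphic functions on the compact
Riemann surface of the field $\R(t,f)$, whose real points form disjoint
circles. The series determines a real point $o$, where $t$ is a local
coordinate. Follow the circle from $o$ in the direction $t>0$, and stop
at the next point $b$ where $t=0$, $t=\infty$, or $f=\infty$. The
ordered arc $\Gamma:=[o,b]$ is the \Def{real branch} of $f$, and
$\Gamma^\circ:=(o,b)$.

An initial segment $[o,a]$ of $\Gamma$ is mapped bijectively onto
$[0,\rho]$ by $t$. The order $e$ of $t-\rho$ at $a$ is the
\Def{ramification index} of $f$. It is the least common denominator of
the exponents in the Puiseux expansion of $f$ at $\rho$. One has $a=b$
exactly when $f(\rho)=\infty$. When $0\leq t(p)\leq\rho$, we denote by
$\Low p$ the point of $[o,a]$ such that $t(\Low p)=t(p)$.

\subsubsection{Unfolding}
Let $\theta$ be an algebraic function which is continuous on $\Gamma$,
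zero at $o$, and positive and analytic on $\Gamma^\circ$. Its
\Def{unfolding} is
\begin{equation}
\Unf\theta:=1-\sqrt{1-\theta/\max\nolimits_\Gamma\theta},
\end{equation}
where the root is positive near $o$ and is \emph{continued analytically}
along $\Gamma^\circ$. This is possible because the zeros of the radicand
in $\Gamma^\circ$ have even orders. The root may change sign at these
zeros. Since
\begin{equation} \label{equ:unfold}
\theta=(\max\theta)\,\Unf\theta\,(2-\Unf\theta),
\end{equation}
the function $\Unf\theta$ is of the same kind as $\theta$. When $t$ is
bounded on $\Gamma$, we set $\theta_0:=t$ and
$\theta_{n+1}:=\Unf\theta_n$.

We say that $\theta$ \Def{isolates} $a$ if $\theta-\theta(a)$ has a
simple zero at $a$ and no other zero in $\Gamma^\circ$. The functions
$\theta$ and $\varphi\circ\theta$ are \Def{similar} if $\varphi$ is
continuous and increasing, fixes $0$, and is analytic with nonzero
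derivative on $\theta(\Gamma^\circ)$.

\begin{Lemma} \label{lem:unfolding}
Similar functions have similar unfoldings. There is a least $n_0$ such
that $\theta_{n_0}$ attains its maximum only at $b$, and $\theta_n$ is
similar to $\theta_{n_0}$ for all $n\geq n_0$. If some $\theta_n$
isolates $a$, then so does $\theta_{n_0}$.
\end{Lemma}
\begin{proof}
The roots $s$ and $s'$ attached to similar functions satisfy
$s'^2=\psi(s^2)$ with $\psi$ increasing. Hence
$s'=\operatorname{sgn}(s)\sqrt{\psi(s^2)}$, which is analytic with
nonzero derivative at every value taken by $s$ on $\Gamma^\circ$. If
$\theta$ attains its maximum in $\Gamma^\circ$, then differentiating
\eqref{equ:unfold} shows that $\Unf\theta$ has fewer critical points in
$\Gamma^\circ$, counted with multiplicity. Otherwise $\Unf\theta$ is
similar to $\theta$. Finally, by~\eqref{equ:unfold}, if $\theta$
isolates $a$ then so does $\Unf\theta$.
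\end{proof}

\subsubsection{Main theorem}
For an algebraic series $f$, let $S$ be the set of nonzero roots of the
leading coefficient and of the discriminant of its minimal polynomial.
A \Def{period} of $f$ is an integer $m\geq1$ such that $\zeta^m=1$ for
every root of unity $\zeta$ which is a quotient of two elements of $S$.

\begin{Theorem} \label{thm:main}
Let $f\in\N[[t]]$ be algebraic.
\begin{enumerate}
\item Let $m$ be a period of $f$. Then $f\in\NA$ if and only if each
$m$-section of $f$ is a polynomial or an aperiodic element of $\NA$.
\item If $f$ is aperiodic and $f(\rho)=\infty$, then $f\in\NA$ if and
only if $e=2^k$ for some $k\geq0$.
\item If $f$ is aperiodic and $f(\rho)<\infty$, then $f\in\NA$ if and
only if
\begin{itemize}
\item[\rm(A)] $f-f(a)$ has a simple zero at $a$;
\item[\rm(B)] every $p\in(a,b)$ satisfies $t(p)\leq\rho$ and
$f(p)>f(\Low p)$;
\item[\rm(C)] $\theta_{n_0}$ isolates $a$.
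\end{itemize}
\end{enumerate}
\end{Theorem}

\section{Necessity of the conditions} \label{sec:necessity}
In this section the coefficients of the system may be arbitrary
nonnegative real numbers. Let $f=f(0)+Y_1$ have finite radius $\rho$. We
discard the unknowns which are zero and those on which $Y_1$ does not
depend.

\subsection{Blocks}
The \Def{blocks} are the strongly connected components of the dependency
graph, numbered $1,\dots,d$ so that each depends only on itself and on
earlier ones. The equations of a block read $Z=Q(u,Z)$, where the
\Def{inputs} $u$ are the variables, among $t$ and the earlier unknowns,
which occur in them. The block is \Def{linear} if $Q$ is affine in $Z$.
In this case $Z$ is a rational function of $u$.

If $Y_i$ depends on $Y_j$, then $Y_i$ dominates $ct^kY_j$ for some $c>0$
and $k$. Hence the unknowns of a block have a common radius, which is at
least $\rho$ and at most that of any input. At positive arguments,
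$J:=\partial_ZQ$ is irreducible or is the $1\times1$ zero matrix. Let
$\lambda$ be its spectral radius. For positive $t$ below the radius of
the block, $Z'=JZ'+\partial_uQ\,u'$ gives $\lambda<1$. Each nonzero
entry of $J$ lies on a cycle, and hence is finite at this radius. In
particular, nonlinear blocks are finite at their radius.

\begin{Lemma} \label{lem:convex}
Consider a nonlinear block with positive inputs.
\begin{enumerate}
\item If $Z\leq\tilde Z$ are distinct nonnegative solutions, then
$\lambda(Z)<1<\lambda(\tilde Z)$. A nonnegative solution with
$\lambda=1$ is the only nonnegative solution.
\item Let $u$ depend analytically on $s$, and let $Z_0$ be a positive
solution at $s=0$ with $\lambda=1$. For small complex $s$, there are at
most two solutions near $Z_0$. If they are real, they are comparable. If
$u'(0)\leq0$ and $u'(0)\ne0$, they are series in $\pm\sqrt s$ with a
nonzero linear term in each coordinate.
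\end{enumerate}
\end{Lemma}
\begin{proof}
Every nonnegative solution bounds the iterates of $Q$ from $0$. These
converge to a least solution, which is positive because no unknown is
the zero series. With $D:=\tilde Z-Z$, we have
$J(Z)D\leq D\leq J(\tilde Z)D$. Irreducibility gives $D>0$, and
nonlinearity then makes each inequality strict in some coordinate. The
Perron--Frobenius theorem gives the first assertion of (i). Comparison
with the least solution gives the second.

For (ii), let $\ell$ and $v$ be the left and right Perron vectors, and
write $Z=Z_0+wv+z$ with $\ell z=0$. By the implicit function theorem,
the equations modulo $v$ determine an analytic $z=O(|s|+|w|^2)$. The
remaining equation is $\Phi(s,w):=\ell(Q-Z)=0$, where
\[
\Phi(0,w)=\tfrac12\,\ell\,\partial_Z^2Q(v,v)\,w^2+O(w^3),
\qquad \partial_s\Phi(0,0)=\ell\,\partial_uQ\,u'(0).
\]
The coefficient of $w^2$ is positive, so there are two small roots
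$w_1,w_2$. The corresponding solutions differ by $(w_1-w_2)(v+o(1))$.
Under the last hypothesis, $\partial_s\Phi(0,0)<0$.
\end{proof}

The next lemma is essentially due to Banderier and Drmota~\cite{BD15}.
We include a proof because we need the levels that it defines.

\begin{Lemma} \label{lem:levels}
Every singularity of $f$ of modulus $\rho$ is $\rho$ times a root of
unity. Every unknown which is finite at $\rho$ is a convergent series in
$(\rho-t)^{1/2^k}$ with nonzero linear term, for some $k\geq0$ called
its \Def{level}. The level of a block is the largest level of its inputs
if $\lambda<1$ at $\rho$, and is one more if $\lambda=1$.
\end{Lemma}
\begin{proof}
Both parts go by induction on the blocks. Let a block have radius
$\rho'$, and let $|\zeta|=\rho'$ with $\zeta/\rho'$ not a root of unity.
The inputs are analytic at $\zeta$. If $1$ were an eigenvalue of
$J(\zeta)$, Wielandt's theorem would make $J(\zeta)$ diagonally
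conjugate to $J(\rho')$. The product of the entries along a cycle would
then have the same value at $\zeta$ and $\rho'$. This is impossible, as
it is a nonzero series with nonnegative coefficients and no constant
term. So $Z$ is analytic at $\zeta$, by Cramer's rule for a linear block
and by the implicit function theorem otherwise.

Now let a block be finite at $\rho$. Put $s:=(\rho-t)^{1/2^k}$, where
$k$ is the largest level of its inputs and $t$ has level $0$. As a
function of $s$, the input satisfies $u'(0)\leq0$ and $u'(0)\neq0$. If
$\lambda<1$, then $Z$ is analytic in $s$ with derivative
$(1-J)^{-1}\partial_uQ\,u'(0)<0$. If $\lambda=1$, the block is
nonlinear, since $Z=JZ+Q(u,0)$ would force $\lambda<1$. Then
Lemma~\ref{lem:convex} applies.
\end{proof}

The singularities of an $m$-section of $f$ are $m$-th powers of elements
of $S$. If $m$ is a period, two distinct ones cannot differ by a root of
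unity. With Lemmas~\ref{lem:closure} and~\ref{lem:levels}, this proves
Theorem~\ref{thm:main}(i). The unknowns which are infinite at $\rho$ lie
in linear blocks, so they are rational in $t$ and the other unknowns.
Hence $e$ is always a power of $2$. Lemma~\ref{lem:levels} also gives
(A).

\subsection{Continuation past the singularity}
Assume now that $f(\rho)<\infty$. Let $C_j$ be the Riemann surface of
the field generated over $\R$ by $t$ and the first $j$ blocks. Define
the real branch $\tilde\Gamma=[\tilde o,\tilde b]$ of $C_d$ as before,
stopping where $t=0$ or where some coordinate is infinite. Let
$\tilde a$ be the end of its initial segment above $[0,\rho]$.

\begin{Lemma} \label{lem:above}
Every $p\in(\tilde a,\tilde b)$ satisfies $t(p)\leq\rho$,
$Y(p)\geq Y(\Low p)>0$, and $f(p)>f(\Low p)$.
\end{Lemma}
\begin{proof}
If $Y(p)\geq0$, then $Y(p)$ bounds the iterates of $P$ at $t(p)$, so
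$t(p)\leq\rho$ and $Y(p)\geq Y(\Low p)>0$. By connectedness, this holds
on all of $\tilde\Gamma^\circ$. A strict inequality for one unknown
passes to all those depending on it. Therefore $f(p)=f(\Low p)$ implies
$Y(p)=Y(\Low p)$. If also $t(p)<\rho$, the solution is locally unique,
and $p=\Low p$ is a contradiction. It remains to treat $t(p)=\rho$.

The unknown $Y_1$ has the top level $k\geq1$, and $e=2^k$. Call a block
\Def{low} if its level is less than $k$, and \Def{leading} if it has
level $k$ and $\lambda=1$ at $\rho$. There is a leading block, and the
inputs of leading blocks are low. We claim that near each point $p$ with
$t(p)=\rho$, there is a real analytic function $s$ such that
$t=\rho-s^e$ and all low and leading blocks are given by their Puiseux
series in $s$.

This is true at $\tilde a$. Assume it at $p'$, and let $p$ be the next
point where $t=\rho$. Low blocks are even in $s$. By analytic
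continuation, they satisfy $Z(q)=Z(\Low q)$ for all $q\in(p',p)$. The
same identity holds for all leading blocks or for none, according to the
sign of $s$ just after $p'$. By Lemma~\ref{lem:convex}, each leading
block has the value $Z(\tilde a)$ at $p$, and just before $p$ it is
given by its Puiseux series at $s=\pm(\rho-t)^{1/e}$. The sign is the
same for all of them. As $s$ is an analytic function of any leading
unknown, it continues analytically through $p$. This proves the claim.

The remaining blocks have $\lambda<1$ at $\tilde a$. So if
$Y(p)=Y(\tilde a)$, they too are given near $p$ by their Puiseux series
in $s$. Then $p$ and $\tilde a$ are the same branch of the curve, that
is, $p=\tilde a$.
\end{proof}

At $\tilde b$, either $t=0$, or some unknown tends to $+\infty$ and then
so does $f$. With Lemma~\ref{lem:above}, this shows that the projection
to the surface of $f$ maps $(\tilde a,\tilde b)$ onto $(a,b)$. Thus (B)
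holds, and the unfoldings $\tilde\theta_n$ of $t$ on $\tilde\Gamma$ are
the pullbacks of the $\theta_n$.

Let $\pi_j:C_d\to C_j$ be the projection, $a_j:=\pi_j(\tilde a)$, and
$I_j:=\pi_j(\tilde\Gamma^\circ)$. The set $I_j$ is an arc, open at its
origin and possibly closed at its other end.

\begin{Lemma} \label{lem:alternative}
The surjection $\pi:I_j\to I_{j-1}$ has one of the following properties.
\begin{enumerate}
\item The only preimage of $a_{j-1}$ is $a_j$, and $\pi$ is unramified
there.
\item The arc $I_{j-1}$ has a last point $c$. It has a single preimage
$\hat c$, of ramification index $2$. The only preimage $p\leq\hat c$ of
$a_{j-1}$ is $a_j$, which is unramified unless $a_j=\hat c$.
\end{enumerate}
\end{Lemma}
\begin{proof}
If block $j$ is linear, $\pi$ is an isomorphism. Otherwise, call
\Def{critical} the finitely many points of $I_j$ where $\lambda=1$, as
well as their images. By Lemma~\ref{lem:convex}, a critical value has at
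most two preimages in $I_j$, counted with multiplicity. Where
$\lambda<1$, the map $\pi$ is unramified. So (i) holds if there is no
critical point.

Otherwise, let $p_1\geq a_j$ be the first one. The map $\pi$ increases
up to $p_1$. If $\pi(p_1)$ has one preimage counted with multiplicity,
then $\pi>\pi(p_1)$ after $p_1$, and (i) holds. If not, let
$p_2\geq p_1$ be the second preimage. Then $\pi>\pi(p_1)$ on
$(p_1,p_2)$ and $\pi<\pi(p_1)$ outside $[p_1,p_2]$. So $\pi$ attains a
maximum $c$ at a ramified point $\hat c\in[p_1,p_2]$.

To get (ii), it remains to see that $c$ is critical. Suppose that the
largest critical value $c'$ is less than $c$. It has exactly two
preimages $q_1<\hat c<q_2$, and $\lambda\ne1$ on $(q_1,q_2)$. But above
a point just after $c'$, the two solutions near $q_1$ and $q_2$ are
distinct and comparable. So $\lambda-1$ takes both signs on
$(q_1,q_2)$, a contradiction.
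\end{proof}

\begin{Proposition} \label{prop:unfolding}
Condition {\rm(C)} holds. Moreover, let $D_n$ be the multiset of zeros
of $\theta_n-\theta_n(a)$ in $\Gamma^\circ$. If the system has $k$
nonlinear blocks, then the sequence $(D_n)_{n\geq0}$ takes at most $k+1$
values.
\end{Proposition}
\begin{proof}
We show by induction on $j$ that $\tilde\theta_n=y\circ\pi_j$ for some
$n$ and some $y$ which is analytic at every point of $I_j$ and isolates
$a_j$ in $I_j$. For $j=0$, take $y=t$. In case (i) of
Lemma~\ref{lem:alternative}, pull back the function of $I_{j-1}$.

In case (ii), let $y$ be the function of $I_{j-1}$, and let $\sigma$ be
the analytic root of $1-y/\max y$ on $I_{j-1}\setminus\{c\}$. Suppose
that $\sigma^2$ has even order at $c$, possibly zero. Then $1-\sigma$ is
analytic on $I_{j-1}$, isolates $a_{j-1}$, and pulls back to
$\tilde\theta_{n+1}$. Its derivative has fewer zeros in $I_{j-1}$ than
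that of $y$, counted with multiplicity. After finitely many such
replacements, $\sigma^2$ has odd order at $c$.

Now $\tilde\theta_{n+1}$ comes from the analytic function $y^*$ on $I_j$
which equals $1-\sigma\circ\pi$ before $\hat c$ and $1+\sigma\circ\pi$
after $\hat c$. If $y^*(p)=y^*(a_j)$, then $\pi(p)=a_{j-1}$. When
$a_{j-1}\ne c$, we have $\sigma(a_{j-1})\ne0$, so $p<\hat c$ and
$p=a_j$. This zero is simple, since it is simple for $y\circ\pi$. When
$a_{j-1}=c$, the order of $\sigma^2$ at $c$ is $1$, so the only zero
$\hat c$ of $y^*-1$ is simple. This completes the induction, and $j=d$
gives (C).

The construction shows that each $D_n$ pulls back to a fiber
$\pi_j^{-1}(a_j)$ in $\tilde\Gamma^\circ$, with multiplicities. Since
$C_j=C_{j-1}$ for linear blocks, there are at most $k+1$ such fibers.
\end{proof}

\section{Frames} \label{sec:frames}
A frame is an $\N$-algebraic series used as a coordinate. We show that
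if a positivity criterion holds for polynomials in this coordinate, then
it holds for algebraic functions of it.

\subsection{Frames, covers, and admissible functions}

\subsubsection{Definitions}
A \Def{frame} is a pair $(x,\omega)$ with the following properties. The
series $x=t+\cdots\in\NA$ has positive coefficients in all positive
degrees. Its radius $\rho$ satisfies $\alpha:=x(\rho)<\omega\leq1/4$.
With $K:=\{x(t):|t|\leq\rho\}$, the inverse function $t(x)$ is
holomorphic near $K\cup[0,\omega]$, has nonzero derivative on
$K\setminus\{\alpha\}$, and maps $[0,\omega]$ into $[0,\rho]$.

Then $K$ is a closed Jordan domain contained in $|x|\leq\alpha$, the
series $x$ is aperiodic with an even ramification index, and
$\Z[[x]]=\Z[[t]]$.

Let $F\subset\Q((x))$ be a finite extension of $\Q(x,t)$, with Riemann
surface $C$ and origin $o$. Let $\Lambda$ be the connected component of
$o$ in the set of real points where $0\leq x\leq\omega$. We say that $F$
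is a \Def{cover} of the frame if
\begin{enumerate}
\item a neighborhood of $K$ lifts biholomorphically to $C$ through $o$.
We identify it with its lift, and write $a$ for the lift of $\alpha$;
\item $x>\alpha$ on $\Lambda\setminus K$;
\item $F$ is the fraction field of the ring $R_F$ of the elements of
$F\cap\Z[[x]]$ without poles on $K\cup\Lambda$.
\end{enumerate}
So $\Lambda$ is an arc from $o$ to a point where $x=\omega$, along which
$x$ need not be monotone. Algebraic elements of $\Z[[x]]$ which are
holomorphic near $K\cup[0,\omega]$ generate a cover with
$\Lambda=[0,\omega]$. This is the case meant when no cover is specified.

The notation $\Low p$ keeps its meaning. A real function $g$, holomorphic
near $K$ and continuous on $\Lambda$, is \Def{admissible} if
\begin{equation}
\frac{dg}{dx}(a)>0
\qquad\mbox{and}\qquad
g(p)>g(\Low p)\mbox{ for all }p\in\Lambda\setminus K.
\end{equation}
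For instance, $x^k$ is admissible for $k\geq1$. The frame is
\Def{complete} if every admissible element of $\Z[x]$ is in $\NS$.

A \Def{collar} is a closed Jordan domain $W\subset\{|x|<\omega\}$,
symmetric about $\R$ and containing $K$ in its interior. We always take
it so small that a neighborhood of $W$ lifts to $C$, and that this lift
contains all the points of $\Lambda$ above it.

\subsubsection{First properties}

\begin{Lemma} \label{lem:stable}
Fix a collar $W$. Let $y$ denote a real function, continuous on
$W\cup\Lambda$ and holomorphic inside $W$.
\begin{enumerate}
\item If $g$ is admissible, there is $\delta>0$ such that $g+y$ is
admissible whenever $|y|\leq\delta$ on $W$ and $y\geq-\delta$ on
$\Lambda$.
\item For $k\geq1$, there is $c_k$ such that any $y=O(t^k)$ is dominated
by $c_k(\max_W|y|)\,x^k$.
\end{enumerate}
\end{Lemma}
\begin{proof}
For small $\delta$, the function $g+y$ increases on a fixed interval
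around $a$, and compactness handles the rest of $\Lambda$. For (ii), let
$e$ be the ramification index of $x$. We have
$y-y(a)=O(\max_W|y|\cdot|\rho-t|^{1/e})$ in a fixed $\Delta$-domain. The
transfer theorem~\cite[Section VI.3]{FS09} gives
$\langle t^n,y\rangle=O(\max_W|y|\cdot\rho^{-n}n^{-1-1/e})$ uniformly.
On the other hand, $\langle t^n,x^k\rangle$ is positive for $n\geq k$
and is asymptotic to a positive multiple of $\rho^{-n}n^{-1-1/e}$.
\end{proof}

By Cauchy's estimates, an integer series which is small enough on $W$ is
$O(t^k)$. So in a complete frame, there are constants $\delta_k>0$,
depending on $W$, such that for all $y\in\Z[x]$ and integers
$k,\ell\geq1$,
\begin{align}
|y|\leq\delta_k\mbox{ on }W,\quad y\geq-\delta_k\mbox{ on }[0,\omega]
&\quad\Longrightarrow\quad x^k+y\in\NA\cap t\N[[t]], \label{equ:dom1}\\
|y|\leq\ell\delta_0\mbox{ on }W\cup[0,\omega]
&\quad\Longrightarrow\quad \ell(1+x)\pm y\in\NA. \label{equ:dom2}
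\end{align}

\begin{Lemma} \label{lem:catalan}
If $M\geq4$ is an integer and $x=t+Mx^2$, then $(x,1/M)$ is a complete
frame.
\end{Lemma}
\begin{proof}
It is clearly a frame, with $\rho=1/(4M)$ and $\alpha=1/(2M)$. Put
$\zeta:=Mx$ and $\eta:=1-\zeta$, so that $t=x\eta$. For admissible
$g\in\Z[x]$ and large $n$, write $g=\sum_jb_j\zeta^j\eta^{n-j}$, where
$M^jb_j\in\Z$. Since $\zeta^i+\eta^i\in\Z[t]$,
\[
g\equiv\sum_{j>n/2}M^j(b_j-b_{n-j})\,t^{n-j}x^{2j-n}\pmod{\Z[t]},
\]
with integer coefficients. We show that these are positive.

Let $G(\zeta)=\sum_iG_i\zeta^i:=g(x)-g(1/M-x)$. By admissibility,
$G/(2\zeta-1)>0$ on $[0,1]$. We have
$b_j-b_{n-j}=\binom njG^{[n]}(j/n)$, where
$G^{[n]}(\zeta):=\sum_iG_i\binom{n\zeta}i/\binom ni$. The polynomials
$G^{[n]}$ have bounded degree, are odd about $1/2$, and tend to $G$. So
$G^{[n]}/(2\zeta-1)>0$ on $[0,1]$ for large $n$.
\end{proof}

\subsection{Approximation with integer coefficients}
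We use Cartan's Theorem B and the Oka--Weil theorem~\cite{Hor90}, as
well as Mergelyan's theorem. In the next lemma, $W$ is any symmetric
closed Jordan domain in $|x|<1$ with $0$ in its interior, and
$0<\omega,r<1$. For $h=(h_1,\dots,h_n)$, put $\mathfrak m:=(x,h)$ and
\begin{equation}
B_1:=W\times\{|h_i|\leq r\},\qquad
B_2:=[0,\omega]\times[-r,r]^n,\qquad B:=B_1\cup B_2.
\end{equation}

\begin{Lemma} \label{lem:approx}
For any ideal $I$ of $\Z[x,h]$ and $\epsilon>0$, there is $N$ with the
following property. Let $\Psi$ be a real continuous function on $B$
vanishing at the zeros of $I$. Assume that $\Psi|_{B_1}$ extends
holomorphically near $B_1$, that this extension lies locally in the
ideal generated by $I$, and that its Taylor series at $0$ is in
$I+\mathfrak m^NI\,\R[[x,h]]$. Then $\Psi$ is within $\epsilon$ on $B$
of an element of $I$.
\end{Lemma}
\begin{proof}
Let the $E_j$ generate $I$. Choose $N$ such that the sum of $|\mu E_j|$,
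over all $j$ and all monomials $\mu$ of degree at least $N$, is less
than $\epsilon/2$ on $B$. Let the $G_i$ be the products $\mu E_j$ with
$\deg\mu=N$. It suffices to approximate $\Psi$, minus an element of $I$,
by polynomial combinations of the $G_i$. Indeed, we then take real parts
of the coefficients of the $\mu E_j$ and round them.

After subtracting an element of $I$, the function $\Psi$ lies locally
near $B_1$ in the ideal of the $G_i$. As $B_1$ is polynomially convex,
Theorem B and the Oka--Weil theorem let us subtract a polynomial
combination of the $G_i$ so that the remainder is small on $B_1$. This
remainder is close to a continuous $\Psi_1$ which vanishes near $B_1$
and near the common zeros of the $G_i$. Write $\Psi_1=\sum A_iG_i$ with
$A_i:=\Psi_1\overline{G_i}/\sum_l|G_l|^2$. By the Stone--Weierstrass
theorem, $A_i$ is a limit of sums of functions $\chi(x)h^\nu$, with
$\chi$ continuous on $W\cup[0,\omega]$ and zero on $W$. By Mergelyan's
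theorem, each $\chi$ is a limit of polynomials.
\end{proof}

The hypothesis on the Taylor series holds for all $N$ when this series
is in $I\,\Z[[x,h]]$. In one variable, we use the lemma with $I$
generated by a monomial $cx^k$, without further mention.

\subsection{From polynomials to algebraic functions}
We fix a complete frame. In the definition of $B$, we now take for $W$ a
collar, and $r:=4/5$.

\begin{Lemma} \label{lem:absorb}
Fix $W$, $n\geq1$, and an admissible $g\in\Z[x]$. There is $\delta>0$
such that every $H\in\Z[x,h]$ with $|H|\leq\delta$ on $B_1$ and
$H\geq-\delta$ on $B_2$ satisfies
\[
g+H=g_0+P(x+h_1,x-h_1,\dots,x+h_n,x-h_n)
\]
for some $g_0\in\NS$ and some proper $P$.
\end{Lemma}
\begin{proof}
Let $\mathcal P$ be the set of proper polynomials in the
$Y_i^\pm:=x\pm h_i$. Choose $\alpha<\alpha_1<\alpha_2$ with
$\alpha_2\in W$, and a collar $W'\subset W\cap\{|x|<\alpha_1\}$. We
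construct $q\in\Z[x]$ such that $H+q\in\mathcal P$, with $q$ so small on
$W'\cup[0,\omega]$ that $g_0:=g-q$ is admissible. We fix first a large
$k$, and then a small $\delta<\alpha^k$.

From $(2x)^Lh_i^j=x^j(Y_i^+-Y_i^-)^j(Y_i^++Y_i^-)^{L-j}$ we get, for
large $L$,
\[
(2x)^{nL}(H+x^k)=\sum_{\nu\in\{0,\dots,L\}^n}A_\nu(x)
\prod_i(Y_i^+)^{\nu_i}(Y_i^-)^{L-\nu_i},\qquad A_\nu\in\Z[x].
\]
The quotients $A_\nu/\prod_i\binom L{\nu_i}$ are the Bernstein
coefficients of $H+x^k$ on the cube $[-x,x]^n$. Uniformly for
$x\in[\alpha,\omega]$, they are within $O(1/L)$ of values of $H+x^k$. So
we can fix $L\geq2$ such that all $A_\nu$ are positive on
$[\alpha,\omega]$.

Let $\kappa$ be continuous with values in $[0,1]$, equal to $0$ on
$W'\cup[0,\alpha_1]$ and to $1$ on $[\alpha_2,\omega]$. Take
$\chi_0\in\Z[x]$ close to $\kappa/(2x)^{nL}$, with a precision depending
on $H$ and $L$, and put $\chi:=(2x)^{nL}\chi_0$. By~\eqref{equ:dom1},
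$x^k+\chi_0A_\nu\in\NA$ for all $\nu$. Expanding
$(2x)^{nL}=\prod_i(Y_i^++Y_i^-)^L$ gives
\[
\chi\,(H+x^k)+x^k(2x)^{nL}\in\mathcal P.
\]

Next write $(1-\chi)H=\sum c_\nu(x)h^\nu$. Cauchy's estimates on $W$,
and the smallness of $1-\chi$ beyond $\alpha_2$, give
$|c_\nu|\leq2\delta r^{-|\nu|}$ on $W'\cup[0,\omega]$. Put
$\hat c_\nu:=x^k$ if $|\nu|\leq k$, and
$\hat c_\nu:=\lceil r^{-|\nu|}\rceil(1+x)$ otherwise. By
\eqref{equ:dom1} and~\eqref{equ:dom2}, $\hat c_\nu\pm c_\nu\in\NA$ when
$\delta$ is small in terms of $k$. Repeated use of the identity
\[
3Ax+ch_i=(A+c)Y_i^++AY_i^-+(A-c)x
\]
shows that $\hat c_\nu(3x)^{|\nu|}\pm c_\nu h^\nu\in\mathcal P$. Hence
$H+q\in\mathcal P$ for
\[
q:=\chi x^k+x^k(2x)^{nL}+\sum_{c_\nu\ne0}\hat c_\nu(3x)^{|\nu|}.
\]
Since $|x|\leq1/4$, we have
$|q|\leq(3+4^n)4^{-k}+4\sum_{|\nu|>k}(15/16)^{|\nu|}$. This bound does
not depend on $H$ and tends to $0$ as $k$ grows.
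\end{proof}

\begin{Proposition} \label{prop:cover}
If $F$ is a cover of a complete frame, then every admissible $f\in R_F$
is in $\NS$.
\end{Proposition}
\begin{proof}
\emph{A smooth model.}
Take a finitely generated subring of $R_F$ containing $x$ and $f$, with
fraction field $F$. Its integral closure $A$ is finitely generated, and
$A\subset R_F$ because $\Z[[x]]$ is integrally closed. Let
$\mathfrak p:=A\cap x\Z[[x]]$. For a prime $\ell$, the completion of $A$
at $(\ell,\mathfrak p)$ is a domain of dimension $2$, since $A$ is
normal and excellent~\cite[\S32]{Mat86}. It maps onto $\Z_\ell[[x]]$,
so this map is an isomorphism. Thus the finitely generated abelian group
$\mathfrak p/(xA+\mathfrak p^2)$ vanishes at every $\ell$, and
$\mathfrak p=xA+\mathfrak p^2$.

Consider any generators $h_1,\dots,h_n\in\mathfrak p$ of $A$ over
$\Z[x]$, with ideal of relations $I$. By the above, $I$ contains
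elements congruent to $h_i-c_ix$ modulo $\mathfrak m^2$, with
$c_i\in\Z$. So $I\,\Z[[x,h]]$ is the whole kernel of the substitution
$h=h(x)$. By normality, $I$ defines a smooth reduced curve $V$, which is
an open subset of $C$.

\emph{Small generators.}
Fix generators $y_1,\dots,y_m\in\mathfrak p$, a collar $W$ on which they
have no pole, and $k$ such that $f^*:=f-x^k$ is admissible. Let
$n:=2m+1$. Let $\delta<r$ be as in Lemma~\ref{lem:absorb} for both $g=x$
and $g=x^k$, and so small that integer series bounded by $\delta$ on $W$
are dominated by $x$. We construct generators $h_1,\dots,h_n$ such that
\begin{equation} \label{equ:small}
|h_i|<\delta/2\mbox{ on }W\cup\Lambda
\qquad\mbox{and}\qquad V\cap B=W\cup\Lambda.
\end{equation}

Subtracting elements of $x\Z[x]$, we may assume that $|y_i|<\delta/4$ on
$W$. This then holds at all points of $\Lambda$ with $x\leq\alpha_3$,
for some $\alpha_3$ to the right of $W$. Choose $L$ such that
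$|x^Ly_i|<\delta/2$ on $W\cup\Lambda$. Choose $\chi\in1+x^L\Z[x]$ close
to a function with values in $[0,1]$, equal to $1$ on $W$ and to $0$
beyond $\alpha_3$. The $2m$ elements $x^Ly_i$ and $\chi y_i$ generate
$A$ and satisfy the bound in~\eqref{equ:small}.

In these coordinates, $W\cup\Lambda$ is open and closed in $V\cap B$, by
the definitions of $\Lambda$ and of a collar. Take the function equal to
$0$ on it and to $2$ on the rest of $V\cap B$. Theorem B extends it
holomorphically near $B_1$, with any prescribed order of vanishing at
$0$, and Tietze's theorem extends it further to $B_2$. Approximate it by
Lemma~\ref{lem:approx} for the unit ideal. We get $h_n\in\mathfrak p$
with $|h_n|<\delta/2$ on $W\cup\Lambda$ and $|h_n|>1$ on the rest.
Adding $h_n$ to the generators gives~\eqref{equ:small}.

\emph{The positive system.}
Let $y\in A$ satisfy $|y|<\delta/2$ on $W$ and $y>-\delta/2$ on
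$\Lambda$. Define $\Phi(x,h):=y(x)$ on $B_1$ and $\Phi:=y$ on $\Lambda$,
and extend $\Phi$ continuously to $B_2$ with $\Phi\geq-\delta/2$. If
$H_0\in\Z[x,h]$ represents $y$, then Lemma~\ref{lem:approx} applies to
$\Phi-H_0$ and $I$, by~\eqref{equ:small} and the first step. So $y$ is
represented by a polynomial $H$ as in Lemma~\ref{lem:absorb}.

Apply this to $y=\pm h_i$ with $g=x$. The series $x\pm h_i$ are in
$t\N[[t]]$ and satisfy a system as in Lemma~\ref{lem:closure}(ii).
Hence they are in $\NA$. Taking now $g=x^k$, we get $x^k+y\in\NS$ for
every $y$ as above.

Finally, the function $q\mapsto\min\{f^*(p):p\in\Lambda,\ x(p)=q\}$ is
lower semicontinuous on $[0,\omega]$, equals $f^*$ near $W$, and exceeds
$f^*(\Low q)$ for $q>\alpha$. So it lies above a continuous admissible
function equal to $f^*$ on $W$. A close approximation $g_1\in\Z[x]$ of
the latter is admissible, and $y:=f^*-g_1$ satisfies the above bounds.
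Therefore $f=g_1+(x^k+y)\in\NS$.
\end{proof}

\section{Sufficiency of the conditions} \label{sec:sufficiency}
We now imitate each unfolding step by an operation on complete frames.
Together with a treatment of poles, this proves Theorem~\ref{thm:main}.

\subsection{Folding a frame}

\begin{Proposition} \label{prop:fold}
Let $(x,\omega)$ be a complete frame, let $\beta$ be a real algebraic
number with
$\max(\alpha/2,\omega^2)\leq\beta\leq\min(\omega,10^{-3})$, and let
$M:=\lfloor1/(4\beta)\rfloor$. There is an algebraic series
$\gamma\in x+x^2\Z[[x]]$, holomorphic near $K\cup[0,\omega]$, with
$\gamma'>0$ on $[0,\omega]$ and $\gamma(\beta)=1/(4M)$, such that
\begin{equation}
\xi=\gamma+M\xi^2
\end{equation}
defines a complete frame $(\xi,1/M)$ of radius $t(\min(\alpha,\beta))$.
\end{Proposition}
\begin{proof}
\emph{Construction of $\gamma$.}
As $0\leq1/(4M)-\beta<5\beta^2$, a greedy expansion gives
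$\phi=x+\sum_{n\geq2}c_nx^n\in\N[[x]]$ with $c_2\leq5$,
$c_n\leq1/\beta$, and $\phi(\beta)=1/(4M)$. These bounds give
$\phi(\omega)<1$, and $|\phi'-1|\leq1/2$ for $|x|\leq3\beta$. Choose a
symmetric closed Jordan neighborhood $W$ of
$\{|x|\leq2\beta\}\cup[0,\omega]$ on which $\phi=1/(4M)$ only at
$\beta$.

We replace $\phi$ by an algebraic series with the same value at $\beta$.
Let $\mu\in\Z[x]$ be the minimal polynomial of $\beta$. Choose $0<r<1$
such that $|\phi-1/(4M)|>2r$ at the other roots of $\mu$ in $W$. Choose
a truncation $\phi_0=x+\cdots$ of $\phi$ within $r/2$ of $\phi$ on $W$.
The ideal
\[
I:=\bigl(\mu(x),\ 1-4M(h+\phi_0(x))\bigr)
\]
contains a unit of $\Z[[x,h]]$. It has a single zero in $B=B_1$. This
zero lies above $\beta$, the two generators are local coordinates there,
and $\Psi:=h+\phi_0-\phi$ vanishes there. So Lemma~\ref{lem:approx}
gives $E\in I$ arbitrarily close to $\Psi$, and then
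$E\equiv h\pmod{\mathfrak m^2}$. By Rouch\'e's theorem, $E$ has a unique
root $h(x)$ in $|h|<r$ for each $x\in W$. It is close to $\phi-\phi_0$,
and its Taylor series is in $x^2\Z[[x]]$. Put $\gamma:=\phi_0+h(x)$.
Since $E\in I$, we have $\gamma(\beta)=1/(4M)$.

For a close approximation, $\gamma$ is univalent near
$\{|x|\leq2\beta\}\supset K$, it satisfies $\gamma'>0$ on $[0,\omega]$
and $\gamma(\omega)<1$, and its coefficients in $t$ are at least those
of $x/2$, by Lemma~\ref{lem:stable}. It is admissible, so
$\gamma\in\NA$ by Proposition~\ref{prop:cover}. The formula
$x=\gamma^{-1}(\xi-M\xi^2)$ now shows that $(\xi,1/M)$ is a frame of the
stated radius.

Put $c:=1/(2M)$ and $\bar p:=2c-p$. For $g\in\Z[\xi]$, let
$\Delta g(p):=(g(\bar p)-g(p))/(\bar p-p)$, which is a polynomial in
$p$. Let $g$ be admissible for the new frame. We prove that $g\in\NS$.

\emph{The case where $\Delta g>0$ on $[0,c]$.}
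Expand $g=\sum g_n\gamma^n$. By Lemma~\ref{lem:catalan}, the tails of
this expansion from some index $N_0$ on are $\N$-algebraic in $\gamma$,
hence in $t$. Also $\sum ng_n(4M)^{-n}=+\infty$, as $g'(c)>0$. By
Proposition~\ref{prop:cover}, it suffices to show that
$G_N:=\sum_{n<N}g_n\gamma(x)^n$ is admissible for the old frame when $N$
is large.

If $\beta>\alpha$, then $G_N\to g$ uniformly near $K$, which settles a
fixed neighborhood of $\alpha$. For $N\geq N_0$, the $G_N$ increase to
$g$ on $[0,\beta]$ and to $+\infty$ beyond. Dini's argument gives
$G_N(p)>g(\Low p)\geq G_N(\Low p)$ on the rest of $(\alpha,\omega]$. If
$\beta\leq\alpha$, then for $p\geq\alpha$,
\[
G_N(p)-G_N(\Low p)\geq(\gamma(p)-\gamma(\alpha))
\sum_{N_0\leq n<N}ng_n\gamma(\alpha)^{n-1}-O(p-\alpha),
\]
with a constant independent of $N$. The sum tends to $+\infty$, and so
does $G_N'(\alpha)$.

\emph{The general case.}
If $\beta\leq\alpha$, admissibility means exactly that $\Delta g>0$. So
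let $\beta>\alpha$. Then $\alpha':=\xi(\rho)<c$, and admissibility gives
$\Delta g>0$ on $[0,\alpha']$. Choose $\alpha'<p_1<p_2<c$ such that
$\Delta g>0$ on $[0,p_2]$. We shall correct $\Delta g$ on $[p_2,c]$ by
means of an element of $\NA$ whose own $\Delta$ is negative there.
Approximations below are made in the variable $\gamma$, on the union of
$[0,\gamma(\omega)]$ and a disk $D$ centered at $0$, whose radius lies
strictly between $\gamma(\alpha)$ and $\gamma_1:=p_1-Mp_1^2$.

Take $\chi\in1+2M\gamma\Z[\gamma]$ close to a continuous function with
values in $[-1/2,1]$, equal to $1$ on $D$ and to $-1/2$ from $\gamma_1$
on. Put $y:=c+(\xi-c)\chi\in\xi\Z[\xi]$. Then
\[
y-My^2=\chi^2\gamma+\frac{1-\chi^2}{4M}\in\Z[\gamma].
\]
With the limiting function in place of $\chi$, the right-hand side
equals $\gamma$ near $K$ and exceeds $\gamma(\alpha)$ on
$(\alpha,\omega]$. By Lemma~\ref{lem:stable}, the actual right-hand side
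is admissible for the old frame and has nonnegative coefficients. So it
is in $\NA$, and hence $y\in\NA$. The ratio $\eta(p):=y(\bar p)/y(p)$
lies in $(0,1)$ on $[p_1,c)$, with $\eta(c)=1$ and $\eta'(c)>0$.

On $[p_1,c]$, admissibility gives
$g(p)-g(\Low p)>\max(0,g(p)-g(\bar p))$, because $t(\bar p)=t(p)$.
Choose a continuous $v\geq0$ on $[0,c]$, zero on $[0,p_1]$, such that
\[
v(p)<g(p)-g(\Low p)\mbox{ on }[p_1,c],\qquad
v(p)>\max(0,g(p)-g(\bar p))\mbox{ on }[p_2,c].
\]
By Dini's argument, we can fix $N$ such that
\begin{equation} \label{equ:correct}
\Delta g(p)+v(p)\,\frac{1-\eta(p)^N}{\bar p-p}>0\quad\mbox{on }[0,c].
\end{equation}
Regard $v/y^N$ on $[0,c]$ as a function of $\gamma\in[0,1/(4M)]$. Extend
it by $0$ on $D$ and by a constant beyond $1/(4M)$. Let $\psi$ be the
sum of a high power of $\gamma$ and of a much closer approximation of
this function in $\Z[\gamma]$. By Lemma~\ref{lem:stable} and
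Proposition~\ref{prop:cover}, $\psi\in\NA$.

Let $g^*:=g-\psi y^N\in\Z[\xi]$. Then $\Delta g^*$ is close to the
left-hand side of~\eqref{equ:correct}, so it is positive. The upper
bound on $v$ gives the admissibility inequalities for $g^*$ up to $c$,
as in Lemma~\ref{lem:stable}, and $\Delta g^*>0$ gives them beyond $c$.
By the previous case $g^*\in\NS$, and so $g\in\NS$.
\end{proof}

\subsection{Poles}

\begin{Proposition} \label{prop:pole}
Let $F$ be a cover of a complete frame $(x,1/M)$, where $M$ is an
integer. Assume that $\Lambda$ has a single point $b$ where $2Mx=1$, and
that $b\geq a$. Let $f\in F\cap\Z[[t]]$ have $b$ as its only pole on
$K\cup\Lambda$, with $f\to+\infty$ just before $b$. If $b\ne a$, assume
also that $df/dx>0$ at $a$ and that $f(p)>f(\Low p)$ on $(a,b)$. Then
$f\in\NS$.
\end{Proposition}
\begin{proof}
There is $w\in R_F$ with a simple zero at $b$, increasing there along
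$\Lambda$. Indeed, with $A$ as in Proposition~\ref{prop:cover}, take an
integer multiple of a uniformizer in the Dedekind ring $A\otimes\Q$. For
large $k$, the series $\sigma:=2Mx+x^kw$ is admissible with nonnegative
coefficients, so $\sigma\in\NA$. Moreover, $0\leq\sigma<1$ before $b$,
$\sigma>1$ after $b$, and $1-\sigma$ has a simple zero at $b$. If
$b\ne a$, then $\sigma^N\to0$ uniformly near $K$ and on compact subsets
of $[o,b)$.

Any series satisfying the hypotheses has eventually positive
coefficients, by the transfer theorem. Its tails satisfy the hypotheses
too. So we may assume that $f\in t\N[[t]]$, and we proceed by induction
on the order of the pole.

If this order is at least $2$, then $(1-\sigma^N)f$ has a pole of
smaller order. It satisfies the hypotheses for large $N$, since just
before $b$ it is at least $(1-\sigma)f$, which tends to $+\infty$. So
$f-\sigma^Nf\in\NS$, and Lemma~\ref{lem:closure}(ii) concludes.

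Let the pole be simple, so that $f\to-\infty$ just after $b$. For large
$N$, the function $f-\sigma^N$ satisfies the hypotheses and is less than
$-1$ everywhere after $b$. Subtract from $f$ a tail of $\sigma^N$,
starting so late that the difference $g$ is in $t\N[[t]]$. The omitted
part of $\sigma^N$ is a polynomial in $t$ with values in $[0,1]$ on
$\Lambda$. So $g$ satisfies the hypotheses and is negative after $b$.
Hence $y:=(1-\sigma)g\in R_F$ is nonnegative on $\Lambda$ and positive
from $a$ on. We claim that
\[
G_L:=(1-\sigma^L)g=(1+\sigma+\dots+\sigma^{L-1})\,y
\]
is admissible for large $L$.

If $b\ne a$, then $G_L\to g$ near $K$, and the $G_L$ increase to $g$
before $b$ and to $+\infty$ from $b$ on. Dini's argument applies. If
$b=a$, then for $p$ after $a$,
\[
G_L(p)\geq L\Bigl(1+\frac{L-1}2(\sigma(p)-1)\Bigr)y(p),
\qquad G_L(\Low p)\leq L\,y(\Low p),
\]
while $y(\Low p)/y(p)=1+O(\sigma(p)-1)$. The derivative of $G_L$ at $a$
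is $Ly'+\binom L2\sigma'y$, which is eventually positive. This proves
the claim. By Proposition~\ref{prop:cover} and
Lemma~\ref{lem:closure}(ii), $g\in\NA$, and so $f\in\NA$.
\end{proof}

\subsection{End of the proof of the main theorem}
\label{subsec:end}
Let $f\in\N[[t]]$ be aperiodic and satisfy the conditions of
Theorem~\ref{thm:main}(ii) or (iii). Its coefficients are integers, so
$\rho\leq1$. If $\rho=1$, then $f$ is rational, as is every algebraic
integer series of radius $1$~\cite{Fat06}. By Soittola's
theorem~\cite{Soi76}, a rational series of $\N[[t]]$ with a unique pole
of least modulus is $\N$-rational, hence in $\NA$. So we assume that
$\rho<1$. Let $\nu$ be the order of $t-t(b)$ at $b$, and let
$J:=n_0+v_2(\nu)+1$, where $v_2$ is the $2$-adic valuation.

\subsubsection{Two reductions}
We may assume that $\rho$ is as small as we wish in terms of $J$.
Indeed, let $m$ be odd and let $f_i$ be an $m$-section. By aperiodicity,
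$t^if_i(t^m)-f(t)/m$ is holomorphic in $t$ near $[0,\rho]$, and $t$
stays in $[0,\rho]$ along $\Gamma$. So $f_i$ is aperiodic of radius
$\rho^m$, has the same $e$, and its real branch is identified with
$\Gamma$, analytically on $\Gamma^\circ$. Conditions (A) and (B) are
preserved. Since $t^m$ is similar to $t$, so are $n_0$ and (C). The new
value of $\nu$ divides $m\nu$, so the inequality $J>n_0+v_2(\nu)$
persists. By Lemma~\ref{lem:closure}, it suffices to treat the $f_i$.

We may also assume that $f\to+\infty$ at $b$. This is clear if
$t(b)>0$. If $t(b)=0$, the $N$-th shift of $f$ equals
$(f(p)-f(\Low p))/t(p)^N+O(1)$ near $b$. By (B), it tends to $+\infty$
for large $N$. Shifting changes neither $\Gamma$ nor the conditions.

\subsubsection{A tower of frames}
Let $(x_0,\omega_0)$ be the frame of Lemma~\ref{lem:catalan} with
$M=\lfloor1/(4\rho)\rfloor-1$. Its radius lies in $(\rho,4\rho/3]$. So
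$x_0$ is a function on $\Gamma$ similar to $t$, and
$x_0(\rho)\geq\alpha_0/2$. Suppose that $(x_n,\omega_n)$ is a complete
frame and that $x_n$ continues along $\Gamma$, with values in
$[0,\omega_n]$, to a function similar to $\theta_n$. Apply
Proposition~\ref{prop:fold} to the algebraic number
$\beta_n:=\max_\Gamma x_n$. The new frame $(x_{n+1},\omega_{n+1})$
satisfies
\begin{equation}
x_{n+1}=\tfrac12\,\omega_{n+1}\,\Unf(\gamma\circ x_n)
\quad\mbox{on }\Gamma,
\end{equation}
so $x_{n+1}$ is similar to $\theta_{n+1}$. For $n\geq1$ the radius is
$\rho$, and $\alpha_n=x_n(a)\leq\beta_n$. Since
$\rho\leq\beta_n\leq\omega_n\leq6\cdot5^n\rho$, the hypotheses of
Proposition~\ref{prop:fold} hold for all $n<J$ when $\rho$ is small.

Consider the surface of $\Q(t,f,x_n)$ along $\Gamma$. Locally, passing
from $n$ to $n+1$ amounts to adjoining $\sqrt{\beta_n-x_n}$. This does
not change the local coordinates on $\Gamma^\circ$. At $b$, it replaces
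the local coordinate by its square root exactly when $\beta_n-x_n$ has
odd order. So the order $\nu_n$ of $x_n-x_n(b)$ at $b$ is halved if it
is even and $x_n(b)=\beta_n$, and is unchanged otherwise. We have
$\nu_0=\nu$, and for $n\geq n_0$ the maximum $\beta_n$ is attained only
at $b$. Hence $\nu_{J-1}$ is odd.

\subsubsection{Conclusion}
Put $(x,\omega):=(x_J,\omega_J)$ and $F:=\Q(t,f,x)$. In a suitable local
coordinate at $b$, the function $f$ is even and $x-\omega/2$ is odd.
Beyond $b$, the real curve therefore retraces $\Gamma$ backwards, with
the same values of $f$ and with $x$ replaced by $\omega-x$. It reaches a
copy of $o$, where $x=\omega$ and $x$ is a local coordinate. Thus
$\Lambda$ is $\Gamma$ followed by its mirror image. On it, $b$ is the
only point where $x=\omega/2$, and the only pole of $f$.

The function $x$ is a local coordinate at $a$, and $x>\alpha$ after $a$.
When $a\ne b$, this is (C). When $a=b$, it holds because $\nu=e$ is a
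power of $2$, so that $\nu_J=1$. With aperiodicity, this shows that $f$
is meromorphic in $x$ near $K$, with no pole on $K\setminus\{b\}$.
Finally, $(1-2x/\omega)^Nf\in R_F$ for large $N$. Hence $F$ is a cover,
and Proposition~\ref{prop:pole} gives $f\in\NS\cap\N[[t]]=\NA$. This
proves Theorem~\ref{thm:main}. \qed

\section{Consequences and examples} \label{sec:examples}
We derive the results announced in the introduction, and then apply the
criterion to explicit series.

\subsection{Consequences}

\begin{Theorem} \label{thm:decidable}
There is an algorithm which decides whether an algebraic series of
$\Q[[t]]$, given by its minimal polynomial and enough initial terms, is
$\N$-algebraic. When it is, the algorithm outputs a positive system for
it.
\end{Theorem}
\begin{proof}
For $f\in\N[[t]]$, the conditions of Theorem~\ref{thm:main} can be
tested. A period and the sections are computed by elimination, and the
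dominant singularities of a given branch can be
located~\cite[Section VII.7]{FS09}. The arc $\Gamma$ is followed by
cylindrical decomposition and Newton--Puiseux expansions, which also
give the orders of zeros. Each $\theta_n$ is an explicit algebraic
function with a computable algebraic maximum, and the unfolding stops by
Lemma~\ref{lem:unfolding}. The remaining conditions are semialgebraic.

For arbitrary $f$, run three processes in parallel. The first enumerates
the elements of $\NA$, tests their equality with $f$ by elimination, and
accepts if it finds $f$. The second rejects if it finds a coefficient
outside $\N$. The third runs the above test and rejects if it fails. By
Theorem~\ref{thm:main}, one of them gives an answer, and any answer is
correct.
\end{proof}

\begin{Theorem} \label{thm:fatou}
An $\R_+$-algebraic series with integer coefficients is $\N$-algebraic.
\end{Theorem}
\begin{proof}
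By linear algebra, it is algebraic over $\Q(t)$. Its sections are
$\R_+$-algebraic, by the proof of Lemma~\ref{lem:closure}. Since
Section~\ref{sec:necessity} allows real coefficients, the conditions of
Theorem~\ref{thm:main} hold.
\end{proof}

\begin{Theorem} \label{thm:hierarchy}
For every $k\geq1$, there is $f\in\NA$ with
$\langle t^n,f\rangle\sim c\rho^{-n}n^{-3/2}$, $c>0$, such that the
least number of nonlinear blocks in a positive system for $f$ is $k$.
\end{Theorem}
\begin{proof}
Let $M_{k-1}:=2\cdot4^k$ and $M_n:=4M_{n+1}-1$ for $n<k-1$. Define
$z_0:=t$, $z_{n+1}=z_n+M_nz_{n+1}^2$, and $f:=z_k$. This system has $k$
nonlinear blocks. At $\rho=1/(4M_0)$, only the first one has
$\lambda=1$, which gives the asymptotics.

In the coordinate $f$, the real branch is $[0,1/M_{k-1}]$. On it, $z_n$
has range $[0,1/(4M_n)]$ for $n<k$, so $\theta_{n+1}=2M_nz_{n+1}$. The
point $a$ is double in $D_0$ and simple in $D_1$. For $1\leq n<k$, we
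have $z_{n+1}(a)\geq1/(2M_0)>1/M_n-1/(M_n+1)$. So $z_{n+1}$ takes the
value $1/M_n-z_{n+1}(a)$, at a point which lies in $D_n$ and not in
$D_{n+1}$. Thus $D_0,\dots,D_k$ are distinct, and
Proposition~\ref{prop:unfolding} concludes.
\end{proof}

The possible growth rates, whose study was begun in~\cite{BD15}, can
also be determined.

\begin{Proposition}
The radii of the nonpolynomial $\N$-algebraic series are exactly the
algebraic numbers in $(0,1]$.
\end{Proposition}
\begin{proof}
Such a radius is algebraic and at most $1$, and $1/(1-t)$ has radius
$1$. If $\rho<1$ is algebraic and $m$ is large, the first step of the
tower in Section~\ref{subsec:end} gives $x_1\in\NA$ of radius $\rho^m$.
Then $x_1(t^m)$ has radius $\rho$.
\end{proof}

\subsection{Examples}

\subsubsection{A failure of {\rm(B)}}
Let $c_n$ be the Catalan numbers. The integers
$5c_n-c_{n+1}=\frac{n+8}{n+2}c_n$, starting with $4,3,5,11,28,78$, are
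positive and asymptotic to $c_n$. Their series satisfies
$f(p)-f(\Low p)=(5t-1)\sqrt{1-4t}/t^2$ after $a$. This is negative for
$t<1/5$, so no unambiguous context-free grammar is counted by these
numbers.

\subsubsection{A failure of {\rm(C)} alone}
Define $v,f\in t\Z[[t]]$ by
\[
v=t(1+13v)^2,\qquad v=f-4f^2+5f^3.
\]
The series $v$ has radius $\rho=1/52$, and $v(\rho)=1/13$. The cubic has
a local maximum $2/25>1/13$, followed by a local minimum $2/27<1/13$. As
a function of $v$, the series $f$ is holomorphic for $|v|<2/25$. So its
only dominant singularity in $t$ is a square root at $\rho$, and some
tail of $f$ is in $\N[[t]]$. In the coordinate $f$, the real branch of
this tail is $[0,+\infty]$, and (A) and (B) hold. But $n_0=1$, and
$\theta_1=26v/(1+13v)$ takes the value $\theta_1(a)=1$ three times. So
no tail of $f$ is in $\NA$. The returns to $t=\rho$ are not the
obstruction by themselves, since they also occur in
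Theorem~\ref{thm:hierarchy}.

\subsubsection{Chebyshev's factorial ratios}
The integers
\[
\frac{(30n)!\,n!}{(15n)!\,(10n)!\,(6n)!}
\]
have an algebraic generating series $f$, as observed by Rodriguez
Villegas~\cite{RV07}. It is hypergeometric, with a single finite nonzero
singular point $\rho$, where the local monodromy is a complex
reflection~\cite{BH89}. By Stirling's formula,
$f\sim c(\rho-t)^{-1/2}$. So $f(\rho)=\infty$ and $e=2$. By
Theorem~\ref{thm:main}(ii), these integers count the words of an
unambiguous context-free language by length.

\section*{Conclusion and perspectives}
The counting sequences of unambiguous bud generating systems are now
described by a decidable condition on their algebraic curves. Three
questions remain. First, our systems come from approximation theorems,
so we have no useful bound on their size, and they do not give natural
bijections. Second, Proposition~\ref{prop:unfolding} gives only a lower
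bound on the number of nonlinear blocks, and one may ask whether the
least such number is computable. Third, the series of color types
of~\cite{Gir19} have several variables, whereas unfolding relies on the
real branch being an arc. A characterization in several variables would
need another invariant.

\end{document}
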